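\documentclass[reqno,12pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Gradient estimates on lattices]{On gradient estimates for
$p$-harmonic functions on integer lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the graph $p$-Laplace equation on $\bZ^{d}$. An estimate of
Cheng--Yau type is proved for all $p\in(1,\infty)$ and all $d$. For
$p\geq2$, and for $p$ slightly less than $2$, the first differences
satisfy a scale invariant H\"older estimate, and solutions of linear
growth are affine.
\end{abstract}

\maketitle

\section{Introduction}

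The $p$-Laplace equation on a graph is met in the theory of nonlinear
networks, in coarse geometry, and in semi-supervised learning. On the
lattice $\bZ^{d}$ it is also a monotone difference scheme and the Euler
equation of the simplest degenerate convex lattice energy.

For $p$-harmonic functions in $\bR^{d}$ three facts are basic. A positive
solution in a ball of radius $R$ satisfies $|Du|\leq Nu/R$ at the center.
The gradient is H\"older continuous (see \cite{Di83}, \cite{Le}). As a
consequence, entire solutions of linear growth are affine. The first
fact holds even on manifolds of nonnegative Ricci curvature, see
\cite{CY} for $p=2$ and \cite{KN}, \cite{WZ} for general $p$. One
naturally asks whether these facts survive on the lattice.

For $p=2$ they do, and this goes back to Heilbronn \cite{He} and Duffin
\cite{Du}. Gradient estimates for the linear equation on graphs under
curvature conditions can be found in \cite{BH}. For $p\ne2$ Holopainen
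and Soardi \cite{HS} proved the Harnack inequality on a large class of
graphs, which includes $\bZ^{d}$. It bounds the increments of a solution
by a small negative power of $R$, which falls short of the natural order
$1/R$. We know of no published proof of any of the three facts on
$\bZ^{d}$ for $p\ne2$ and $d\geq3$.

One reason why the question is not routine is that on large scales the
lattice equation does not resemble the usual $p$-Laplace equation. Its
limit is the orthotropic equation
\begin{equation}\label{ortho}
\sum_{j=1}^{d}D_{j}\big(|D_{j}u|^{p-2}D_{j}u\big)=0,
\end{equation}
which ceases to be uniformly elliptic whenever {\em one\/} component of
the gradient vanishes, however large the others are. Solutions of
\eqref{ortho} are locally Lipschitz (see \cite{FF}, \cite{BBLV}), and in
the plane they are continuously differentiable \cite{BB}. These results
give no control of the differences on the scale of the mesh.

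We prove that the first fact holds on $\bZ^{d}$ for all $p$ and $d$. We
prove the other two in every dimension for $p>p_{0}$, where
$p_{0}=p_{0}(d)<2$. The same is true on all Cayley graphs of finitely
generated abelian groups. For $1<p\leq p_{0}$ we obtain only a weaker
Liouville theorem, and we do not settle the last two questions in that
range.

The main tool is Theorem \ref{thm basic}. It estimates the difference of
a solution in one direction, and needs ellipticity only in this direction
and only on one interval of slopes. We use De Giorgi's iteration, but no
Sobolev inequality is available. Its role is played by the observation
that a Lipschitz function which is steep on a segment is also steep, on
average, on the nearby parallel segments. The terms coming from the
cut-off function are summed by parts once more, so that the nonlinearity
is never differentiated. For \eqref{ortho} a device of this kind is used
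in \cite{BB} and \cite{BBL}.

To get the H\"older estimate we combine Theorem \ref{thm basic} with a
compactness argument in the spirit of \cite{AL} and with intrinsic scaling
(see \cite{Di93}). This requires the everywhere differentiability of
solutions of equations like \eqref{ortho}. We prove it in full in Section
\ref{sec diff} as a tool, and make no claim of priority for that step.
The idea of working near an extreme point of the range of the gradient
comes from \cite{DS}, \cite{CF}, and \cite{Mo}.

We finish this section with notation. Points of $\bR^{d}$ are written as
$x=(x^{1},\dots,x^{d})$, the standard basis is $e_{1},\dots,e_{d}$, and
$$
|x|_{\infty}=\max_{j}|x^{j}|,\qquad Q_{r}=\{x:|x|_{\infty}\leq r\}.
$$
By $D_{j}$ we mean $\partial/\partial x^{j}$, by $Du$ the gradient, and
$D_{z}u=z\cdot Du$. The letter $N$ stands for finite constants that may
change from one occurrence to the next.

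\section{Main results}

Fix an integer $d\geq1$ and a number $p\in(1,\infty)$. For functions on
$\bZ^{d}$ set
$$
\delta_{j}u(x)=u(x+e_{j})-u(x),\qquad
\bar\delta_{j}u(x)=u(x)-u(x-e_{j}),
$$
and let $\varphi(t)=|t|^{p-2}t$. The graph $p$-Laplace equation is
\begin{equation}\label{plap}
\sum_{j=1}^{d}\bar\delta_{j}\varphi(\delta_{j}u)(x)
=\sum_{y:\,|y-x|=1}\varphi\big(u(y)-u(x)\big)=0 .
\end{equation}
If $R\geq1$ is an integer, we call $u$ {\em $p$-harmonic in $Q_{R}$\/}
when it is defined on $Q_{R}\cap\bZ^{d}$ and satisfies \eqref{plap} on
$Q_{R-1}\cap\bZ^{d}$. Oscillations of such functions are taken over
lattice points.

\begin{theorem}\label{thm lip}
There is a constant $N=N(d,p)$ such that, if $u$ is $p$-harmonic in
$Q_{R}$, then for all $j$ and $x\in Q_{R-1}\cap\bZ^{d}$
\begin{equation}\label{lip}
|\delta_{j}u(x)|\leq\frac{N}{R-|x|_{\infty}}\osc_{Q_{R}}u .
\end{equation}
If, moreover, $u>0$, then
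\begin{equation}\label{cy}
|\delta_{j}u(0)|\leq Nu(0)/R .
\end{equation}
\end{theorem}

\begin{theorem}\label{thm hol}
There is $p_{0}=p_{0}(d)<2$ with the following property. For each
$p>p_{0}$ there are $\alpha\in(0,1)$ and $N$, depending only on $d$ and
$p$, such that, if $u$ is $p$-harmonic in $Q_{R}$, then for all $j$ and
$x\in Q_{R/2}\cap\bZ^{d}$
\begin{equation}\label{hol}
|\delta_{j}u(x)-\delta_{j}u(0)|
\leq N|x|^{\alpha}R^{-1-\alpha}\osc_{Q_{R}}u .
\end{equation}
\end{theorem}

The next two theorems concern entire solutions.

\begin{theorem}\label{thm liou}
Let $u$ satisfy \eqref{plap} in $\bZ^{d}$. Then $u$ is affine in each of
the following cases:

(i) $p>p_{0}$ and
$\liminf_{R\to\infty}R^{-1-\alpha}\osc_{Q_{R}}u=0$;

(ii) $p\in(1,\infty)$ and
$\liminf_{R\to\infty}R^{-1}\osc_{Q_{R}}(u-\xi\cdot x)=0$ for some
$\xi\in\bR^{d}$.
\end{theorem}

\begin{theorem}\label{thm gen}
Let $\varphi_{1},\dots,\varphi_{d}\in C^{1}(\bR)$, and assume that each
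$\varphi_{j}'$ is nonnegative and vanishes at no more than one point. If
$$
\sum_{j=1}^{d}\bar\delta_{j}\varphi_{j}(\delta_{j}u)=0
\quad\text{in}\quad\bZ^{d}
$$
and all $\delta_{j}u$ are bounded, then $u$ is affine.
\end{theorem}

The proofs are given in Section \ref{sec proofs}. They rely on the
estimate of Section \ref{sec main}, on the two convergence lemmas of
Section \ref{sec limit}, and on the differentiability result of Section
\ref{sec diff}.

\begin{remark}
Let $G$ be an abelian group generated by $s_{1},\dots,s_{d}$. Consider
the $p$-Laplace equation on its Cayley graph,
$$
\sum_{j=1}^{d}\big[\varphi(u(g+s_{j})-u(g))
+\varphi(u(g-s_{j})-u(g))\big]=0 .
$$
If $\pi:\bZ^{d}\to G$ is the homomorphism with $\pi(e_{j})=s_{j}$, then
$u\circ\pi$ satisfies \eqref{plap}, and $\pi(Q_{R})$ lies between the
balls of radii $R$ and $dR$ of the word metric. Hence the above theorems
carry over to $G$, with constants depending only on $p$ and the number of
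generators. In particular, for $p>p_{0}$ a solution on $G$ of at most
linear growth is a constant plus a homomorphism $G\to\bR$.
\end{remark}

\begin{remark}
If $d\geq2$, then necessarily $\alpha\leq1/(p-1)$. Indeed, take $g$ on
$\bZ$ with $\varphi(g(n+1)-g(n))=n$. Then $g(x^{1})-g(x^{2})$ satisfies
\eqref{plap}, is not affine, and its oscillation in $Q_{R}$ is of order
$R^{p/(p-1)}$.
\end{remark}

\section{The basic estimate}\label{sec main}

We have to allow different steps in different directions. For
$h=(h_{1},\dots,h_{d})\in(0,1]^{d}$ put
$$
\cM_{h}=h_{1}\bZ\times\dots\times h_{d}\bZ,\quad H=h_{1}\cdots h_{d},
\quad\|h\|=\big(1+\ln(1/H)\big)^{2}\max_{j}h_{j}.
$$
On $\cM_{h}$ we write $T_{j}f(x)=f(x+h_{j}e_{j})$ and
$$
\delta_{j}f=(T_{j}f-f)/h_{j},\qquad
\bar\delta_{j}f=(f-T_{j}^{-1}f)/h_{j}.
$$
In this section measures and integrals refer to the measure giving mass
$H$ to each point of $\cM_{h}$. We have
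$\delta_{j}(fg)=\delta_{j}f\,T_{j}g+f\delta_{j}g$ and, if $g$ has finite
support,
\begin{equation}\label{parts}
\int g\,\bar\delta_{j}f=-\int f\,\delta_{j}g,\qquad
\int g\,\delta_{j}f=-\int T_{j}f\,\delta_{j}g .
\end{equation}

Let $\varphi_{1},\dots,\varphi_{d}$ be nondecreasing functions from
$[-1,1]$ to $[-1,1]$. A function $u$ on $\cM_{h}\cap Q_{1}$ is called an
{\em $h$-solution\/} if $|\delta_{j}u|\leq1$ for all $j$ wherever these
differences are defined, and
\begin{equation}\label{heq}
\sum_{j=1}^{d}\bar\delta_{j}\sigma_{j}=0,\qquad
\sigma_{j}:=\varphi_{j}(\delta_{j}u),
\end{equation}
at every point whose $2d$ neighbors lie in $Q_{1}$. Note that $-u$ is
then an $h$-solution for the functions $-\varphi_{j}(-t)$. Therefore each
upper estimate below has a counterpart from below.

\begin{theorem}\label{thm basic}
Let $k\in\{1,\dots,d\}$, $\gamma,\kappa\in(0,1]$, and
$[a,a+\kappa]\subset[-1,1]$. Assume that
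\begin{equation}\label{window}
\varphi_{k}(t)-\varphi_{k}(s)\geq\gamma(t-s)\quad\text{for}\quad
a\leq s\leq t\leq a+\kappa .
\end{equation}
There is $\varepsilon=\varepsilon(d,\gamma,\kappa)>0$ such that, if
$\|h\|\leq\varepsilon$ and $u$ is an $h$-solution with
\begin{equation}\label{flat}
u(x+te_{k})-u(x)\leq at+\varepsilon\quad\text{for}\quad
t>0,\quad x,\,x+te_{k}\in\cM_{h}\cap Q_{1},
\end{equation}
then $\delta_{k}u(0)\leq a+\kappa$.
\end{theorem}

We need two lemmas. In both of them $u$ is an $h$-solution,
\eqref{window} holds, and $N=N(d,\gamma)$. Set
$$
w=\delta_{k}u,\qquad\mu(b,r)=|\{w>b\}\cap Q_{r}|,
$$
and for $a\leq b<b'\leq a+\kappa$ let
$$
v=\min\big((w-b)_{+},\,b'-b\big).
$$

\begin{lemma}\label{lem energy}
If $r+\rho\leq3/4$ and $\max_{j}h_{j}\leq\rho/10$, then
$$
\int_{Q_{r}}(\delta_{k}v)^{2}\leq N\rho^{-2}\mu(b,r+\rho).
$$
\end{lemma}

Proof. Take $\eta=\zeta\chi$, where $\zeta$ depends only on $x^{k}$ and
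$\chi$ only on the other coordinates, both with values in $[0,1]$. We
require that $\eta=1$ in $Q_{r+\rho/4}$, $\eta=0$ outside $Q_{r+\rho/2}$,
$|D\eta|\leq N/\rho$, and $|D^{2}\eta|\leq N/\rho^{2}$. Put
$\psi=\eta^{2}$. Apply $\delta_{k}$ to \eqref{heq}, multiply by $v\psi$,
and use \eqref{parts}. This gives
\begin{equation}\label{tested}
\sum_{j}\int\delta_{k}\sigma_{j}\,\delta_{j}(v\psi)=0 .
\end{equation}

For $j\ne k$ let $y_{j}(x)$ be that one of the points $x$,
$x+h_{j}e_{j}$ at which $\chi$ is larger, with $y_{j}(x)=x$ in case of a
tie. The choice does not depend on $x^{k}$. Define
$$
v_{j}(x)=v(y_{j}(x)),\quad\psi_{j}=\min(\psi,T_{j}\psi)\quad(j\ne k),
\qquad v_{k}=v,\quad\psi_{k}=T_{k}\psi .
$$
Then for all $j$
$$
\delta_{j}(v\psi)=\psi_{j}\,\delta_{j}v+v_{j}\,\delta_{j}\psi .
$$
Since $\delta_{k}\delta_{j}u=\delta_{j}w$ and $\varphi_{j}$ is
nondecreasing, we have $\delta_{k}\sigma_{j}\,\delta_{j}v\geq0$. By
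\eqref{window}, also
$\delta_{k}\sigma_{k}\,\delta_{k}v\geq\gamma(\delta_{k}v)^{2}$. Hence
\eqref{tested} and the second formula in \eqref{parts} yield
$$
\gamma\int(T_{k}\eta\,\delta_{k}v)^{2}
\leq\sum_{j}\int T_{k}\sigma_{j}\,
\big[\delta_{k}v_{j}\,T_{k}\delta_{j}\psi
+v_{j}\,\delta_{k}\delta_{j}\psi\big].
$$

Here $|\sigma_{j}|\leq1$, $0\leq v\leq1$, and
$|\delta_{k}\delta_{j}\psi|\leq N\rho^{-2}$. If $j\ne k$, then
$$
\delta_{k}v_{j}(x)=(\delta_{k}v)(y_{j}(x)),\qquad
|T_{k}\delta_{j}\psi(x)|\leq N\rho^{-1}(T_{k}\eta)(y_{j}(x)),
$$
and each point equals $y_{j}(x)$ for at most two $x$. If $j=k$, we use
$$
|T_{k}\delta_{k}\psi|\leq N\rho^{-1}T_{k}\eta+Nh_{k}\rho^{-2},\qquad
h_{k}|\delta_{k}v|\leq v+T_{k}v .
$$
It follows that
$$
\gamma\int(T_{k}\eta\,\delta_{k}v)^{2}
\leq N\rho^{-1}\int T_{k}\eta\,|\delta_{k}v|+N\rho^{-2}\mu(b,r+\rho).
$$
The function $T_{k}\eta\,\delta_{k}v$ vanishes outside a set of measure
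$2\mu(b,r+\rho)$, and $T_{k}\eta=1$ in $Q_{r}$. Cauchy's inequality now
finishes the proof.

\medskip

By a {\em $b$-run\/} we mean a set of $m\geq1$ consecutive points of
$\cM_{h}$ on a line parallel to $e_{k}$, at all of which $w>b$. Its length
is $mh_{k}$.

\begin{lemma}\label{lem runs}
Let $\max_{j}h_{j}\leq\rho/10$.

(i) If $r+2\rho\leq3/4$, $\ell\leq\rho$, and no $b$-run in $Q_{r+\rho}$ is
longer than $\ell$, then
$$
\mu(b',r)\leq N\ell^{2}\rho^{-2}(b'-b)^{-2}\mu(b,r+2\rho).
$$

(ii) If $r+\rho\leq3/4$, then the length of any $(b+\rho)$-run in $Q_{r}$
is at most $4d\rho^{-1}\mu^{1/d}(b,r+\rho)$.
\end{lemma}

Proof. (i) Let $m$ be the integer part of $\ell/h_{k}$, and let
$x\in Q_{r}$ be such that $w(x)>b'$. The $m+1$ points $x-ih_{k}e_{k}$,
$0\leq i\leq m$, cannot form a $b$-run. Thus $v$ vanishes at one of them,
while $v(x)=b'-b$. Therefore
$$
(b'-b)^{2}\leq mh_{k}^{2}\sum_{i=1}^{m}(\delta_{k}v)^{2}(x-ih_{k}e_{k}).
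$$
Summing over such $x$ we get
$$
(b'-b)^{2}\mu(b',r)\leq\ell^{2}\int_{Q_{r+\rho}}(\delta_{k}v)^{2},
$$
and Lemma \ref{lem energy} applies.

(ii) Suppose the run starts at $x$ and has length $\lambda$. Then
$\lambda\leq2$ and $u(x+\lambda e_{k})-u(x)\geq(b+\rho)\lambda$. Set
$s=\rho\lambda/(4d)$, and take $y\in\cM_{h}\cap Q_{s}$ with $y^{k}=0$.
Since $|\delta_{j}u|\leq1$,
$$
u(x+y+\lambda e_{k})-u(x+y)\geq(b+\rho/2)\lambda .
$$
Let $\lambda'/h_{k}$ be the number of points of the shifted run at which
$w>b$. As $w\leq1$ and $b\geq-1$, the left-hand side above is at most
$b\lambda+2\lambda'$. Hence $\lambda'\geq\rho\lambda/4\geq s$. For each
$j\ne k$ there are at least $s/h_{j}$ choices of $y^{j}$, and all the
shifted runs lie in $Q_{r+\rho}$. So $\mu(b,r+\rho)\geq s^{d}$, which is
our assertion.

\medskip

{\bf Proof of Theorem \ref{thm basic}}. From now on the constants may also
depend on $\kappa$. By \eqref{flat}, no $(a+\kappa/4)$-run in $Q_{5/8}$ is
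longer than $4\varepsilon/\kappa$. For small $\varepsilon$, Lemma
\ref{lem runs} (i) with $r=1/2$ and $\rho=1/8$ gives
$$
\mu(a+\kappa/2,1/2)\leq N_{1}\varepsilon^{2}=:\mu_{*}.
$$
Put $\rho_{n}=\kappa(n+1)^{-2}/20$ and
$$
b_{0}=a+\kappa/2,\quad b_{n+1}=b_{n}+2\rho_{n},\qquad
r_{0}=1/2,\quad r_{n+1}=r_{n}-2\rho_{n}.
$$
Then $b_{n}<a+\kappa$ and $r_{n}>0$ for all $n$. Let $n_{*}$ be the least
integer such that $2^{-n_{*}}\leq H$. We claim that, if $\varepsilon$ is
small enough, then
\begin{equation}\label{induct}
\mu(b_{n},r_{n})\leq2^{-n}\mu_{*},\qquad0\leq n\leq n_{*}.
\end{equation}

Assume that \eqref{induct} holds for some $n<n_{*}$. Then
$n+1\leq2(1+\ln(1/H))$, so that $\max_{j}h_{j}\leq\rho_{n}/10$ as soon as
$\varepsilon\leq\kappa/800$. By Lemma \ref{lem runs} (ii), no
$(b_{n}+\rho_{n})$-run in $Q_{r_{n}-\rho_{n}}$ is longer than
$$
\ell_{n}:=4d\rho_{n}^{-1}(2^{-n}\mu_{*})^{1/d}.
$$
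If $\ell_{n}\leq\rho_{n}$, part (i) of the same lemma shows that
$$
\mu(b_{n+1},r_{n+1})\leq N_{2}\rho_{n}^{-6}(2^{-n}\mu_{*})^{1+2/d}.
$$
The numbers $\rho_{n}^{-1}$ grow only polynomially. Hence we can fix
$\varepsilon$ so that $\mu_{*}<1$ and, for all $n\geq0$,
$$
\ell_{n}\leq\rho_{n},\qquad
N_{2}\rho_{n}^{-6}(2^{-n}\mu_{*})^{2/d}\leq1/2 .
$$
With this choice \eqref{induct} follows by induction.

For $n=n_{*}$ the right-hand side of \eqref{induct} is less than the mass
$H$ of a single point. Thus $w\leq b_{n_{*}}<a+\kappa$ in $Q_{r_{n_{*}}}$,
and the proof is complete.

\section{Passage to the limit}\label{sec limit}

Let $u^{m}$ be $h^{m}$-solutions corresponding to functions
$\varphi_{j}^{m}$, $m=1,2,\dots$, and assume that $\|h^{m}\|\to0$ and
$u^{m}(0)=0$. Extend each $u^{m}$ to $Q_{1}$ so that
$|u^{m}(x)-u^{m}(y)|\leq\sum_{j}|x^{j}-y^{j}|$. Along a subsequence the
$u^{m}$ converge uniformly to a function $U$ with $|D_{j}U|\leq1$. In this
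section we suppose that the whole sequence converges.

\begin{lemma}\label{lem weak}
If $\varphi_{j}^{m}\to\varphi_{j}$ uniformly on $[-1,1]$ and the
$\varphi_{j}$ are continuous, then
\begin{equation}\label{pde}
\sum_{j=1}^{d}D_{j}\big(\varphi_{j}(D_{j}U)\big)=0
\end{equation}
in the sense of distributions in the interior of $Q_{1}$.
\end{lemma}

Proof. This is Minty's argument. Extend $\delta_{j}u^{m}$ and
$\sigma_{j}^{m}=\varphi_{j}^{m}(\delta_{j}u^{m})$ as constants to the cells
of the mesh. Along a subsequence they converge locally weakly to $D_{j}U$
and to some $\sigma_{j}$, respectively. By \eqref{heq},
$\sum_{j}D_{j}\sigma_{j}=0$.

Let $\zeta\geq0$ be smooth with support inside $Q_{1}$. Testing
\eqref{heq} with $\zeta u^{m}$ we get
$$
\sum_{j}\int\sigma_{j}^{m}\,\delta_{j}u^{m}\,T_{j}\zeta
=-\sum_{j}\int\sigma_{j}^{m}u^{m}\,\delta_{j}\zeta .
$$
The right-hand side tends to
$$
-\sum_{j}\int\sigma_{j}UD_{j}\zeta\,dx
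=\sum_{j}\int\sigma_{j}\zeta D_{j}U\,dx .
$$
This allows us to pass to the limit in the inequality
$$
\sum_{j}\int\big(\sigma_{j}^{m}-\varphi_{j}^{m}(t_{j})\big)
(\delta_{j}u^{m}-t_{j})\,T_{j}\zeta\geq0,
$$
valid for all constants $t_{j}\in[-1,1]$. Consequently, almost everywhere
$$
\sum_{j}\big(\sigma_{j}-\varphi_{j}(t_{j})\big)(D_{j}U-t_{j})\geq0
\quad\text{for all}\quad t_{1},\dots,t_{d}\in[-1,1].
$$
Take $t_{i}=D_{i}U$ for $i\ne j$ and let $t_{j}\to D_{j}U$ from each
available side. Since also
$\varphi_{j}(-1)\leq\sigma_{j}\leq\varphi_{j}(1)$, we conclude that
$\sigma_{j}=\varphi_{j}(D_{j}U)$, as required.

\medskip

In the next lemma we impose the following condition.

\smallskip
(C) For each $\kappa\in(0,1/2)$ there is $\gamma\in(0,1]$ such that, for
all $m$ and $k$, every interval of length $4\kappa$ in $[-1,1]$ contains an
interval $[a,a+\kappa]$ on which $\varphi_{k}^{m}$ satisfies
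\eqref{window}.
\smallskip

\begin{lemma}\label{lem conv}
Let (C) hold and let $U$ be differentiable at the origin. If
$x_{m}\in\cM_{h^{m}}$ and $x_{m}\to0$, then
$\delta_{k}u^{m}(x_{m})\to D_{k}U(0)$ for each $k$.
\end{lemma}

Proof. Put $\xi=DU(0)$ and fix $\kappa\in(0,1/2)$. By symmetry it is
enough to show that $\delta_{k}u^{m}(x_{m})\leq\xi^{k}+4\kappa$ for large
$m$. We may assume that $\xi^{k}+4\kappa<1$.

Take $\gamma$ and $[a_{m},a_{m}+\kappa]\subset[\xi^{k},\xi^{k}+4\kappa]$
from (C), and take $\varepsilon$ from Theorem \ref{thm basic}. Choose
$r\in(0,1/2)$ so that $|U(x)-\xi\cdot x|\leq\varepsilon r/4$ in $Q_{2r}$.
For large $m$ the function $r^{-1}u^{m}(x_{m}+ry)$ of $y$ is an
$(h^{m}/r)$-solution. It satisfies \eqref{flat} with $a=a_{m}$, and
$\|h^{m}/r\|\leq\|h^{m}\|/r\leq\varepsilon$. Theorem \ref{thm basic} gives
$\delta_{k}u^{m}(x_{m})\leq a_{m}+\kappa$, which proves our claim.

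\section{Differentiability of the limit functions}\label{sec diff}

In this section integrals and measures are those of Lebesgue. We assume
that $\varphi_{j}\in C^{1}[-1,1]$, that $0\leq\varphi_{j}'\leq\Lambda$,
and that each $\varphi_{j}'$ has at most one zero. We denote this zero by
$t^{j}$, and put $t^{j}=2$ if there is none.

\begin{theorem}\label{thm diff}
Let $U$ be a Lipschitz solution of \eqref{pde} in a neighborhood of the
origin, with $|D_{j}U|\leq1$. Then $U$ is differentiable at the origin.
\end{theorem}

Introduce $V=(V_{1},\dots,V_{d})$ by
$$
V_{j}=G_{j}(D_{j}U),\qquad G_{j}(t)=\int_{0}^{t}\sqrt{\varphi_{j}'(s)}\,ds .
$$
Below $\eta$ denotes a smooth function with compact support in the domain
of $U$.

\begin{lemma}\label{lem cacc}
We have $V\in W^{1,2}_{\rm loc}$, and for all $z\in\bR^{d}$ and $A\in\bR$
\begin{equation}\label{cacc}
\int_{\{D_{z}U>A\}}|D_{z}V|^{2}\eta^{2}
\leq4\Lambda\int(D_{z}U-A)_{+}^{2}|D\eta|^{2}.
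\end{equation}
\end{lemma}

Proof. Write $\Delta f(x)=(f(x+sz)-f(x))/s$ for small $s>0$, and let
$\sigma_{j}=\varphi_{j}(D_{j}U)$. By Cauchy's inequality and the bound on
$\varphi_{j}'$,
$$
\Delta\sigma_{j}\,\Delta D_{j}U\geq(\Delta V_{j})^{2},\qquad
|\Delta\sigma_{j}|\leq\sqrt{\Lambda}\,|\Delta V_{j}| .
$$
Test the equation $\sum_{j}D_{j}\Delta\sigma_{j}=0$ with
$(\Delta U-A)_{+}\eta^{2}$. We obtain \eqref{cacc} with $\Delta$ in place
of $D_{z}$. For large negative $A$ this shows that
$V\in W^{1,2}_{\rm loc}$. As $s\downarrow0$ along a suitable sequence,
$\Delta V\to D_{z}V$ and $\Delta U\to D_{z}U$ almost everywhere, and
\eqref{cacc} follows from Fatou's lemma.

\medskip

We now single out a candidate for $DU(0)$. Let $K_{r}$ be the essential
range of $DU$ in $Q_{r}$. These sets are compact and decrease as
$r\downarrow0$. Let $\xi$ be a point at which the function
$$
\Phi(q)=\sum_{j}\big(|q^{j}-t^{j}|+|q^{j}-t^{j}|^{2}\big)
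$$
attains its maximum over $\bigcap_{r}K_{r}$. Put
$J=\{j:\xi^{j}=t^{j}\}$ and define $\nu\in\bR^{d}$ by
$$
\nu^{j}=0\quad(j\in J),\qquad
\nu^{j}={\rm sign}(\xi^{j}-t^{j})+2(\xi^{j}-t^{j})\quad(j\notin J).
$$
Then for all $q$
$$
\Phi(q)-\Phi(\xi)\geq\nu\cdot(q-\xi)
+\sum_{j\in J}|q^{j}-\xi^{j}|+|q-\xi|^{2}.
$$
The number $\tau=\tau(r):=\max_{K_{2r}}\Phi-\Phi(\xi)$ tends to zero as
$r\downarrow0$. Fix a small $r$ and replace $U(x)$ with $U(rx)/r$, which
also satisfies \eqref{pde}. Then almost everywhere in $Q_{2}$
\begin{equation}\label{deficit}
f:=\tau+\nu\cdot(\xi-DU)\geq\sum_{j\in J}|D_{j}U-\xi^{j}|+|DU-\xi|^{2}.
\end{equation}
Two features of $f$ matter. It involves only the derivatives $D_{k}U$ with
$k\notin J$, and it dominates the {\em first\/} powers of
$|D_{j}U-\xi^{j}|$ for $j\in J$.

Choose $\beta\in(0,1]$ so that $\varphi_{k}'>0$ on
$[\xi^{k}-\beta,\xi^{k}+\beta]\cap[-1,1]$ for all $k\notin J$, and set
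$\bar f=\min(f,\beta^{2})$. In the rest of the section the constants do
not depend on $r$.

\begin{lemma}\label{lem dg}
We have $\bar f\in W^{1,2}_{\rm loc}$ inside $Q_{2}$. If
$0<b<b'\leq\beta^{2}$ and $\eta$ is supported inside $Q_{2}$, then
\begin{equation}\label{dg}
\int_{\{f<b\}}|D\bar f|^{2}\eta^{2}
\leq\frac{N(b')^{4}}{(b'-b)^{2}}\int_{\{f<b'\}}|D\eta|^{2}.
\end{equation}
\end{lemma}

Proof. If $J=\{1,\dots,d\}$, then $f$ is constant, so we exclude this case.
For $k\notin J$ let $W_{k}$ be the point of
$[\xi^{k}-\beta,\xi^{k}+\beta]$ nearest to $D_{k}U$. It is a Lipschitz
function of $V_{k}$. Hence $W_{k}\in W^{1,2}_{\rm loc}$ and
$|D_{z}W_{k}|\leq N|D_{z}V_{k}|$. Put
$$
f_{1}=\tau+\sum_{k\notin J}\nu^{k}(\xi^{k}-W_{k}),\qquad
f_{2}=\sum_{k\notin J}(W_{k}-\xi^{k})^{2}.
$$
If $|D_{k}U-\xi^{k}|<\beta$ for all $k\notin J$, then $f=f_{1}\geq f_{2}$
by \eqref{deficit}. Otherwise $f\geq\beta^{2}$ and $f_{2}\geq\beta^{2}$.
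Thus $\bar f=\min(\max(f_{1},f_{2}),\beta^{2})\in W^{1,2}_{\rm loc}$, and
$D\bar f=Df_{1}$ almost everywhere on $E:=\{f<\beta^{2}\}$.

Next we check that, for $k,l\notin J$,
\begin{equation}\label{symm}
D_{l}W_{k}=D_{k}W_{l}\quad\text{almost everywhere on}\quad E .
\end{equation}
Functions of class $W^{1,2}$ are almost everywhere differentiable in the
$L^{2}$ sense (see Section 6.1 of \cite{EG}). Let $x\in E$ be such a point
for all $V_{k}$ and $W_{k}$. Since $|D_{k}U(x)-\xi^{k}|<\beta$, there is a
constant $N_{x}$ such that
$$
|D_{k}U-W_{k}|\leq N_{x}|V_{k}-V_{k}(x)|^{2}.
$$
The mean of the right-hand side over $x+Q_{s}$ is $O(s^{2})$. Therefore,
as $s\downarrow0$,
$$
s^{-1}\big(D_{k}U(x+sy)-D_{k}U(x)\big)\to y\cdot DW_{k}(x)
\quad\text{in}\quad L^{1}(Q_{1}).
$$
The distributional identity $D_{l}D_{k}U=D_{k}D_{l}U$ passes to this
limit, and we get \eqref{symm}.

It follows that $D_{l}\bar f=-D_{\nu}W_{l}$ on $E$ for $l\notin J$. For
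$j\in J$ and $s\in(0,1)$ we simply write
$sD_{j}=D_{\nu+se_{j}}-D_{\nu}$. Hence almost everywhere on $E$
\begin{equation}\label{full}
|D\bar f|\leq Ns^{-1}\Big(|D_{\nu}V|
+\sum_{j\in J}|D_{\nu+se_{j}}V|\Big).
\end{equation}

Now take $s=(b'-b)/(2b')$ and $\lambda=(b+b')/2$, so that
$(1+s)b\leq\lambda=(1-s)b'$. Let $z=\nu$ or $z=\nu+se_{j}$ with $j\in J$.
By \eqref{deficit}, the function $f_{z}=\tau+z\cdot(\xi-DU)$ lies between
$(1-s)f$ and $(1+s)f$. Hence $f_{z}\geq0$ and
$$
\{f<b\}\subset\{f_{z}<\lambda\}\subset\{f<b'\}.
$$
For $A=\tau+z\cdot\xi-\lambda$ we have $D_{z}U-A=\lambda-f_{z}\leq b'$, and
\eqref{cacc} gives
$$
\int_{\{f<b\}}|D_{z}V|^{2}\eta^{2}
\leq4\Lambda(b')^{2}\int_{\{f<b'\}}|D\eta|^{2}.
$$
Together with \eqref{full} this yields \eqref{dg}.

\medskip

{\bf Proof of Theorem \ref{thm diff}}. Fix $\theta\in(0,\beta^{2})$. We
show that for all small $r$
\begin{equation}\label{meas}
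|\{f\geq\theta\}\cap Q_{1}|<\theta .
\end{equation}
Assume that \eqref{meas} fails for some $r$, and let $b_{i}=2^{-i}\theta$,
$i\geq1$. The function $\min((b_{i}-\bar f)_{+},b_{i+1})$ vanishes on a
subset of $Q_{1}$ of measure at least $\theta$. By Poincar\'e's inequality
in $L^{1}$, Cauchy's inequality, and \eqref{dg} with $b=b_{i}$,
$b'=2b_{i}$,
$$
b_{i+1}|\{f\leq b_{i+1}\}\cap Q_{1}|
\leq Nb_{i}\,|\{b_{i+1}<f<b_{i}\}\cap Q_{1}|^{1/2}.
$$
Here $N$ depends on $\theta$. Divide by $b_{i}$, square, and sum over
$i=1,\dots,m$. The sets on the right are disjoint, so
\begin{equation}\label{shrink}
|\{f\leq b_{m+1}\}\cap Q_{1}|\leq Nm^{-1/2}.
\end{equation}

Put $c=b_{m+2}$ and
$$
c_{n}=c(1+2^{-n}),\quad r_{n}=(1+2^{-n})/2,\quad
\mu_{n}=|\{f<c_{n}\}\cap Q_{r_{n}}| .
$$
Take $\eta$ with values in $[0,1]$, equal to $1$ in $Q_{r_{n+1}}$,
supported in $Q_{r_{n}}$, and with $|D\eta|\leq N2^{n}$. For
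$g=(c_{n+1}-\bar f)_{+}\eta$, inequality \eqref{dg} gives
$\int|Dg|^{2}\leq N16^{n}c^{2}\mu_{n}$. By the Sobolev inequality in
$L^{1}$ and H\"older's inequality,
$$
2^{-n-2}c\,\mu_{n+2}\leq\int g\leq N\mu_{n}^{1/d}\int|Dg|
\leq N4^{n}c\,\mu_{n}^{1+1/d}.
$$
Thus $\mu_{n+2}\leq N8^{n}\mu_{n}^{1+1/d}$, where $N$ does not depend on
$m$. It follows that $\mu_{n}\to0$ if $\mu_{0}$ is small enough. By
\eqref{shrink} this is so for some $m$ independent of $r$. Hence
$f\geq c$ almost everywhere in $Q_{1/2}$, with $c>0$ independent of $r$.
But $\xi$ belongs to the essential range of $DU$ in $Q_{1/2}$, and so
$\tau(r)\geq c$. This is impossible for small $r$, and \eqref{meas} is
established.

Return to the original function $U$. By \eqref{deficit} and \eqref{meas},
$DU(rx)\to\xi$ in measure on $Q_{1}$ as $r\downarrow0$. The functions
$(U(rx)-U(0))/r$ are uniformly Lipschitz, and therefore they converge to
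$\xi\cdot x$ uniformly on $Q_{1}$. This is the assertion of the theorem.

\section{Proof of Theorems \ref{thm lip}--\ref{thm gen}}
\label{sec proofs}

{\bf Proof of Theorem \ref{thm lip}}. Let $M$ be the maximum of
$(R-|x|_{\infty})|\delta_{j}u(x)|$ over $j$ and
$x\in Q_{R-1}\cap\bZ^{d}$. We may assume that $M>0$ and, changing the sign
of $u$ if necessary, that
$$
M=2\rho L,\qquad\rho=(R-|x_{0}|_{\infty})/2,\qquad L=\delta_{k}u(x_{0})
$$
for some $x_{0}$ and $k$. In $x_{0}+Q_{\rho}$ we have
$|\delta_{j}u|\leq M/\rho=2L$. If $\rho\geq1$, then
$\tilde u(y)=u(x_{0}+\rho y)/M$ is an $h$-solution with $h_{j}=1/\rho$ and
$\varphi_{j}=\varphi$. Moreover,
$$
\delta_{k}\tilde u(0)=1/2,\qquad
\osc_{Q_{1}}\tilde u\leq M^{-1}\osc_{Q_{R}}u .
$$
Condition \eqref{window} holds with $a=\kappa=1/8$ and $\gamma=\gamma(p)$,
but the conclusion of Theorem \ref{thm basic} fails. Hence either
$\osc_{Q_{R}}u>\varepsilon M$, or $\|h\|>\varepsilon$. In the latter case,
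and also if $\rho<1$, we have $\rho\leq N$, so that
$M\leq2NL\leq2N\osc_{Q_{R}}u$. This proves \eqref{lip}.

Now let $u>0$. The lattice has the doubling property and supports the
Poincar\'e inequality. By the Harnack inequality of \cite{HS}, there is
$N_{0}=N_{0}(d,p)$ such that $u\leq N_{0}u(0)$ in $Q_{R/N_{0}}$ if
$R\geq N_{0}$. We get \eqref{cy} by applying \eqref{lip} in this smaller
cube. For $R<N_{0}$ it suffices to observe that \eqref{plap} implies
$\varphi(\delta_{j}u(0))\leq2d\,u^{p-1}(0)$, while
$\delta_{j}u(0)\geq-u(0)$. The proof is complete.

\medskip

For $s\in\bR$ and $t\in[-1,1]$ introduce
$$
\varphi^{(s)}(t)=\frac{\varphi(s+t)-\varphi(s)}{\varphi(s+1)-\varphi(s-1)} .
$$
These functions are increasing and take values in $[-1,1]$. The
denominator is comparable to $(1+|s|)^{p-2}$. Therefore
\begin{equation}\label{lower}
\frac{d}{dt}\varphi^{(s)}(t)\geq c\,\big(\min(1,|t+s|)\big)^{(p-2)_{+}},
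\end{equation}
where $c>0$ is independent of $s$ and locally uniform in $p\in(1,\infty)$.

\begin{lemma}\label{lem half}
There is $p_{0}=p_{0}(d)<2$ such that for each $p>p_{0}$ one can find
$\theta=\theta(d,p)\in(0,1/2)$ with the following property. If
$\|h\|\leq\theta$ and $u$ is an $h$-solution for
$\varphi_{j}=\varphi^{(s_{j})}$ with some $s_{j}\in\bR$, then
$\osc_{Q_{\theta}}\delta_{k}u\leq1$ for all $k$.
\end{lemma}

Proof. If this is false, there are exponents $p_{m}\to p\geq2$, numbers
$\theta_{m}\to0$ and $s_{j}^{m}$, and corresponding $h^{m}$-solutions
$u^{m}$ with $u^{m}(0)=0$, such that for some $k$
$$
\|h^{m}\|\leq\theta_{m},\qquad\osc_{Q_{\theta_{m}}}\delta_{k}u^{m}>1 .
$$
Indeed, either the assertion fails for some $p\geq2$ and we take
$p_{m}=p$, or it fails for a sequence $p_{m}\uparrow2$.

After passing to a subsequence, $u^{m}\to U$ uniformly and
$s_{j}^{m}\to s_{j}\in[-\infty,\infty]$. The nonlinearities converge
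uniformly, to $\varphi^{(s_{j})}$ with exponent $p$ if $s_{j}$ is finite
and to $t/2$ otherwise. Since $p\geq2$, the limits satisfy the assumptions
of Section \ref{sec diff}. By Lemma \ref{lem weak} and Theorem
\ref{thm diff}, $U$ is differentiable at the origin.

In an interval of length $4\kappa$, either the first or the last quarter
lies at distance at least $\kappa$ from $-s_{j}^{m}$. So \eqref{lower}
implies (C). By Lemma \ref{lem conv} the oscillation of $\delta_{k}u^{m}$
in $Q_{\theta_{m}}$ tends to zero, which is a contradiction.

\medskip

{\bf Proof of Theorem \ref{thm hol}}. Take $p_{0}$ and $\theta$ from Lemma
\ref{lem half}. We may assume that $u$ is not constant and that $R$ is so
large that
\begin{equation}\label{large}
2R^{-1/2}(1+d\ln R)^{2}\leq\theta,
\end{equation}
since for bounded $R$ the estimate is trivial. By Theorem \ref{thm lip}
and the homogeneity of \eqref{plap}, it suffices to prove that, if
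$|\delta_{j}u|\leq1$ in $Q_{R/2}$ for all $j$, then
\begin{equation}\label{goal}
|\delta_{j}u(x)-\delta_{j}u(0)|\leq N(|x|/R)^{\alpha}
\quad\text{in}\quad Q_{R/2}.
\end{equation}

For an interval $I=[a,b]$ put
$$
{\mathcal E}(I)=(\varphi(b)-\varphi(a))(b-a).
$$
If $I'\subset I\subset[-1,1]$, then
\begin{equation}\label{size}
{\mathcal E}(I')\leq\frac{|I'|}{|I|}\,{\mathcal E}(I),\qquad
|I|^{\max(p,2)}\leq N{\mathcal E}(I).
\end{equation}
Let $q=\theta/2$, and let $n_{*}$ be the largest integer such that
$q^{n_{*}}\geq R^{-1/2}$. For $n=0,\dots,n_{*}$ we construct intervals
$I_{j}=[m_{j}-\omega_{j},m_{j}+\omega_{j}]\subset[-1,1]$ and a number
$B>0$ with the following properties:

\smallskip
(a) ${\mathcal E}(I_{j})=2^{2-n}$ for all $j$;

(b) the numbers $R_{j}:=B/\omega_{j}$ lie in $[q^{n}R/2,R/2]$;

(c) $\delta_{j}u\in I_{j}$ in the box $\{x:|x^{i}|\leq R_{i}$ for all
$i\}$.
\smallskip

For $n=0$ take $I_{j}=[-1,1]$ and $B=R/2$. Suppose that the construction
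is done for some $n<n_{*}$. Put $h_{j}=1/R_{j}$ and
$$
\tilde u(y)=B^{-1}\Big(u(x)-\sum_{j}m_{j}x^{j}\Big),\qquad
x^{j}=R_{j}y^{j}.
$$
Then $\delta_{j}\tilde u(y)=(\delta_{j}u(x)-m_{j})/\omega_{j}$ lies in
$[-1,1]$ for $y\in Q_{1}$. With $s_{j}=m_{j}/\omega_{j}$ we have
$$
\bar\delta_{j}\varphi(\delta_{j}u)(x)
=\frac{{\mathcal E}(I_{j})}{2B}\,
\bar\delta_{j}\varphi^{(s_{j})}(\delta_{j}\tilde u)(y).
$$
By (a) the factor on the right is the same for all $j$, so $\tilde u$ is an
$h$-solution. By (b) and \eqref{large}, $\|h\|\leq\theta$.

Lemma \ref{lem half} shows that in the box
$\{x:|x^{i}|\leq\theta R_{i}$ for all $i\}$ the values of $\delta_{j}u$ lie
in a subinterval of $I_{j}$ of length at most $|I_{j}|/2$. In view of
\eqref{size}, we can enlarge it to an interval $I_{j}'\subset I_{j}$ with
${\mathcal E}(I_{j}')={\mathcal E}(I_{j})/2$. By \eqref{size} again, its
half-length $\omega_{j}'$ lies in $[\omega_{j}/2,\omega_{j}]$. For $B'=qB$
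we get $qR_{j}\leq B'/\omega_{j}'\leq\theta R_{j}$. Thus $I_{j}'$ and $B'$
satisfy (a)--(c) with $n+1$ in place of $n$.

Now take a lattice point $x\ne0$ in $Q_{R/2}$. Let $n\leq n_{*}$ be the
largest integer such that $|x|_{\infty}\leq q^{n}R/2$. If $n<n_{*}$, then
$q^{n+1}<2|x|/R$. If $n=n_{*}$, then $q^{n+1}<R^{-1/2}$. In both cases
$q^{n+1}\leq N(|x|/R)^{1/2}$. By (a)--(c) and \eqref{size},
$$
|\delta_{j}u(x)-\delta_{j}u(0)|\leq N2^{-n/\max(p,2)}.
$$
This gives \eqref{goal} with $\alpha=\ln2/(2\max(p,2)\ln(1/q))$ and
finishes the proof.

\medskip

{\bf Proof of Theorems \ref{thm liou} and \ref{thm gen}}. In case (i) of
Theorem \ref{thm liou}, let $R\to\infty$ in \eqref{hol} along a suitable
sequence. We see that all $\delta_{j}u$ are constant.

In case (ii), let $R_{m}\to\infty$ be a sequence realizing the lower
limit. By \eqref{lip} with $R=R_{m}$, the differences $\delta_{j}u$ are
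bounded on $\bZ^{d}$. They are bounded by assumption in Theorem
\ref{thm gen}, where we put $R_{m}=m$. In both situations we may rescale
$u$ and the nonlinearities so that $|\delta_{j}u|\leq1$ and
$|\varphi_{j}|\leq1$ on $[-1,1]$. The functions
$$
u^{m}(y)=R_{m}^{-1}\big(u(R_{m}y)-u(0)\big)
$$
are $h^{m}$-solutions with $h_{j}^{m}=1/R_{m}$, and (C) is satisfied. Along
a subsequence they converge to a function $U$.

In case (ii) the function $U$ is linear. In Theorem \ref{thm gen} it is
differentiable at the origin by Lemma \ref{lem weak} and Theorem
\ref{thm diff}. Lemma \ref{lem conv} now shows that for each
$x\in\bZ^{d}$
$$
\delta_{k}u(x)=\delta_{k}u^{m}(x/R_{m})\to D_{k}U(0).
$$
Hence $\delta_{k}u$ is constant, and both theorems follow.

\section{Concluding remarks}

The restriction $p>p_{0}$ enters only through Lemma \ref{lem cacc}, where
we need the functions $\varphi_{j}'$ to be bounded. Sections
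\ref{sec main} and \ref{sec limit} apply to all $p>1$. Thus Theorem
\ref{thm hol} holds for any pair $d,p$ for which Lipschitz solutions of
\eqref{pde} are everywhere differentiable whenever each $\varphi_{j}$ is
linear or of the form $\varphi^{(s)}$. We do not determine the set of such
pairs.

The constant in \eqref{lip} can be computed from the proof. The numbers
$\alpha$ and $p_{0}$ come from a compactness argument, and we have no
explicit values for them.

Finally, the Liouville theorem for solutions of linear growth does not
extend to $p=\infty$. If $d\geq2$, the function $u=x^{1}+\sin x^{2}$ is
not affine, although at each point of $\bZ^{d}$ it equals the average of
its largest and smallest values at the neighboring points.

\end{document}
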